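\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\To}{\mathbb T}
\newcommand{\Gad}{\Gamma^{\dagger}}
\newcommand{\CP}{\mathcal P}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CE}{\mathcal E}
\newcommand{\CR}{\mathcal R}
\newcommand{\CF}{\mathcal F}
\newcommand{\BJ}{\mathbf J}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Generic dispersion relations]{Generic dispersion relations of periodic elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a scalar periodic elliptic operator of second order in $\R^d$, $d\ge2$. The lattice, the metric and the magnetic field are fixed, and only the electric potential varies. We prove that, outside countably many analytic hypersurfaces in the space of potentials, all band crossings are transversal, all critical points of all Bloch functions are non-degenerate, and the critical values are distinct up to time reversal. In particular, every spectral edge is non-degenerate. The potentials for which an edge is attained at infinitely many points form a set of infinite codimension. Two examples show that the first exceptional set can contain a hypersurface and that, in a magnetic field, the second can be non-empty.
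\end{abstract}

\maketitle

\section{Introduction}

Consider in $\R^d$, $d\ge 2$, the operator
\begin{equation}\label{H}
H=H_V=P\cdot gP+V,\qquad P=-i\partial-A,
\end{equation}
whose coefficients are real and periodic with respect to a lattice $\Gamma$. The positive definite matrix $g$ and the vector $A$ are smooth and fixed; $g=I$, $A=0$ gives $-\Delta+V$. We write $\Gad$ for the dual lattice and $\To:=\R^d/\Gamma$. The potential $V$ ranges over $\CP:=L^p(\To;\R)$, where $2\le p<\infty$ and $p>d/2$. Let $B_{jl}:=\partial_jA_l-\partial_lA_j$. If $B\not\equiv0$, we speak of the \emph{magnetic case}. If $B\equiv0$, we remove $A$ by a gauge transformation and a shift of the quasimomentum, and speak of the \emph{real case}.

The fibre operators $H(k):=e^{-ikx}He^{ikx}$ act in $L^2(\To)$. Their eigenvalues $\lambda_0(k)\le\lambda_1(k)\le\dots$ are the \emph{Bloch functions}, and the ranges of these functions fill $\sigma(H)$. A \emph{spectral edge} is an endpoint $\mu$ of a gap, or the bottom of the spectrum. It is called non-degenerate if it has three properties.

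\smallskip
A. The value $\mu$ is taken by a single Bloch function $\lambda_j$.

B. The equation $\lambda_j(k)=\mu$ has finitely many solutions modulo $\Gad$.

C. The Hessian of $\lambda_j$ at each solution is definite.
\smallskip

The conjecture that these properties are generic is discussed in \cite[Conjecture 5.25]{Ku}. For $-\Delta+V$ they always hold at the bottom of the spectrum \cite{KiSi}, whereas a magnetic field can destroy C there \cite{Sh}. Klopp and Ralston \cite{KlRa} showed that A is generic. Filonov and Kachkovskiy \cite{FiKa} proved B for a wide class of operators \eqref{H} with $d=2$, without any genericity assumption. Parnovski and Shterenberg \cite{PaSh} proved that for $d=2$ the edges of all gaps longer than a given $\epsilon$ can be made non-degenerate by a small perturbation which is periodic with respect to $N\Gamma$ for some $N$. Recently Tao and Yang \cite{TaYa} settled the conjecture for $-\Delta+V$: for every $d\ge2$ and every $\Gamma$, properties A--C hold for a residual set of $V\in L^\infty(\To)$.

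These results concern extremal values of the Bloch functions. Saddle points, other local extrema and crossings of bands matter as well, since they produce the van Hove singularities of the density of states. Their generic structure was studied by Colin de Verdi\`ere \cite{CdV2}, who obtained the Morse property for finitely many bands when $d=2$ and the potential is small. Our aim is to describe the whole dispersion relation, for all operators \eqref{H}, and to measure the exceptional sets.

We need some terminology. A \emph{point} of the Bloch variety is a pair $(k_0,E_0)$, where $E_0$ is an eigenvalue of $H(k_0)$; let $m$ be its multiplicity. Two points are \emph{equivalent} if they have the same energy and $k-k'\in\Gad$ or, in the real case, $k+k'\in\Gad$. A point is \emph{symmetric} if we are in the real case and $2k_0\in\Gad$. For $k$ near $k_0$, the $m$ eigenvalues near $E_0$ are those of an analytic Hermitian $m\times m$ matrix $h(k)$, the \emph{effective matrix} (see Section \ref{facts}). We write $h=\lambda I+h^\circ$ with $\tr h^\circ=0$.

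The point is \emph{transversal} if $dh^\circ(k_0)$ maps $\R^d$ onto the space of traceless Hermitian matrices. This is automatic for $m=1$. Near a transversal point the multiplicity persists exactly on the manifold $\Sigma=\{h^\circ=0\}$ of codimension $m^2-1$, and the splitting across $\Sigma$ is conical. The point is \emph{critical} if
\begin{equation}\label{rho}
\tr\big(\rho\,\partial_jh(k_0)\big)=0,\qquad j=1,\dots,d,
\end{equation}
for some Hermitian $\rho\ne0$. At a transversal point this says that $k_0$ is a critical point of $\lambda|_\Sigma$, and $\rho$, normalised by $\tr\rho=1$, is the unique Lagrange multiplier. A transversal critical point is \emph{non-degenerate} if $\det\rho\neq0$ and the Hessian of $\lambda|_\Sigma$ at $k_0$ is non-singular (the last condition is void if $\dim\Sigma=0$). For $m=1$ these are the usual notions.

Finally, a subset of $\CP$ has \emph{codimension at least $c$} if it is covered by countably many real analytic submanifolds of codimension $c$. It has \emph{infinite codimension} if this holds for every $c$.

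\begin{thm}\label{main}
Let $d\ge2$, $\Gamma$, $g$ and $A$ be arbitrary. There is a set $\CE\subset\CP$ of codimension at least one such that the following holds for every $V\notin\CE$.

\emph{(i)} All points of the Bloch variety are transversal, and all symmetric points are simple.

\emph{(ii)} All critical points are non-degenerate.

\emph{(iii)} Inequivalent critical points have different energies, and there are only finitely many of them below any given energy.

\emph{(iv)} Every spectral edge is non-degenerate and is attained at exactly one point, up to equivalence.
\end{thm}

For the edges we can say more.

\begin{thm}\label{edges}
\emph{(i)} The potentials for which A fails at some edge form a set of codimension at least $d+2$.

\emph{(ii)} The potentials for which some edge is attained at $n$ or more inequivalent points form a set of codimension at least $n-1$. In particular, B fails only on a set of infinite codimension.

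\emph{(iii)} In the magnetic case, the potentials with a degenerate edge form a set of codimension at least two.

\emph{(iv)} For $H=-\Delta+V$, $\Gamma=2\Z^d$ and any $d\ge2$, property C fails on a non-empty analytic hypersurface in $\CP$. For any $d\geq3$ there is a magnetic Schr\"odinger operator with analytic coefficients for which B fails at the bottom of the spectrum.
\end{thm}

\begin{rem}
1. By Lemma \ref{codim}, $\CE$ is meagre in each of the spaces $L^\infty$, $C^s$, $C^\infty$, and a random Fourier series with independent continuously distributed coefficients avoids it almost surely. So Theorem \ref{main}(iv) contains the main theorem of \cite{TaYa}, and also that of \cite{PaSh}, with $N=1$ and for all gaps at once. By Theorem \ref{edges}(iv), the codimension in Theorem \ref{main} is optimal.

2. Transversality forces $m^2-1\le d$. Hence for $d=2$ and $V\notin\CE$ there are no crossings at all: every $\lambda_j$ is a real analytic Morse function on the whole torus $\R^2/\Gad$. For $d=3$ the only crossings are isolated conical double (Weyl) points.

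3. Our notion of non-degeneracy at a multiple point is a variant of conditions (N) and (S) of Berkolaiko and Zelenko \cite{BeZe}, who proved that their conditions are generic for families of matrices. By Theorem \ref{main}, the effective matrices for $V\notin\CE$ are generalized Morse families in their sense.

4. The transversality approach to multiple eigenvalues goes back to Arnold \cite{Ar} and Colin de Verdi\`ere \cite{CdV1}. The strategy of showing that transversality fails only in infinite codimension is due to Greilhuber and Kepplinger \cite{GrKe}, who carried it out for an eigenvalue of the Laplace--Beltrami operator. Here it is needed for jets in $k$ of any order, at several points simultaneously. As in \cite{PaSh}, we extract information from the second order effect of a single harmonic. There the frequency is small, which changes the lattice; here it tends to infinity inside $\Gad$.

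5. We do not decide whether B holds for \emph{every} $V$ when $H=-\Delta+V$ and $d\ge3$. Nor do our results apply to discrete operators, which have no high frequencies and for which B can fail on an open set of potentials \cite{FiKa}.
\end{rem}

Section \ref{facts} collects the facts about codimension and effective matrices that we use. In Section \ref{proofs} we prove a general transversality theorem and deduce from it Theorem \ref{main} and parts (i)--(iii) of Theorem \ref{edges}. Section \ref{examples} contains the examples for part (iv).

\section{General facts}\label{facts}

Let $Z$ be a separable real Banach space. By a \emph{$c$-manifold} we mean the zero set of an analytic submersion from an open subset of $Z$ to $\R^c$; a $0$-manifold is an open set. Thus codimension at least $c$ means being covered by countably many $c$-manifolds. This property is preserved by countable unions and, by the Lindel\"of theorem, can be checked locally.

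\begin{lem}\label{codim}
\emph{(a)} If $\CE\subset Z\times\R^n$ has codimension at least $c$, then its projection to $Z$ has codimension at least $c-n$.

\emph{(b)} Let $\CN$ be the common zero set of a family of analytic functions on an open subset of $Z$. If $\CN$ contains no non-empty $c$-manifold for any $c$, then $\CN$ has infinite codimension.

\emph{(c)} In any $c$-manifold in $\CP\times\R^n$, the points with smooth $V$ are dense.

\emph{(d)} Let $\CE\subset\CP$ have codimension at least one, let $W\in\CP$, and let $\{f_j\}$ be the real trigonometric basis. If a Fr\'echet space $X$ contains all $f_j$ and is continuously embedded in $\CP$, then $\{V\in X:W+V\in\CE\}$ is meagre in $X$. If the $\xi_j$ are independent random variables without atoms and $\sum\xi_jf_j$ converges in $\CP$ almost surely, then $W+\sum\xi_jf_j\notin\CE$ almost surely.
\end{lem}

\begin{proof}
(a) We may assume that $n=1$ and $\CE=\{F=0\}\subset U\times I$, where $I$ is an interval and $F$ is a submersion to $\R^c$. Fix $t_0\in I$ and let $(z,t)\in\CE$. If $F(z,\cdot)\equiv0$, then $F(z,t_0)=0$. Otherwise $(z,t)$ belongs to one of the sets $\{\partial_t^{j-1}F_i=0,\ \partial_t^jF_i\ne0\}$, and each of these is a countable union of graphs of analytic functions of $z$. Hence the projection is covered by the zero sets of countably many maps $z\mapsto F(z,\varphi(z))$. The differential of such a map has rank at least $c-1$, so locally some $c-1$ of its components form a submersion.

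(b) Suppose that $\CN$ is covered by countably many $c$-manifolds. We may take them to be analytically diffeomorphic to balls in Banach spaces and to lie in the domain of the family. On each of them some function $F$ of the family is not identically zero. Let $D$ run over the iterated derivatives along vectors from a countable dense set, including the derivative of order zero. By analyticity, each zero of $F$ lies in one of the sets $\{DF=0,\ d(DF)\neq0\}$, which are locally $(c+1)$-manifolds. The claim follows by induction on $c$.

(c) Let $z$ be a zero of the submersion $F$. Choose a $c$-dimensional subspace $Y\subset C^\infty\times\R^n$ on which $dF(z)$ is bijective. By the implicit function theorem, any $z'\in C^\infty\times\R^n$ close to $z$ becomes a zero of $F$ after adding a small element of $Y$.

(d) A $1$-manifold $\{F=0\}$ is the union of the locally closed sets $\{F=0,\ dF[f_j]\ne0\}$. The $j$-th set meets every line parallel to $f_j$ in a discrete set. Its translate by $-W$ therefore intersects $X$ in a nowhere dense set and, by Fubini's theorem, has probability zero.
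\end{proof}

Multiplication by $V\in\CP$ maps $H^2(\To)$ to $L^2(\To)$ with norm at most $C\|V\|_{L^p}$ and has relative bound zero. So analytic perturbation theory \cite{Ka} applies jointly in $(V,k)$. Let $(k_0,E_0)$ be a point of multiplicity $m$ for a potential $V_0$. For $(V,k)$ near $(V_0,k_0)$, let $\Pi(V,k)$ be the spectral projection of $H_V(k)$ for a small interval around $E_0$. We write $m$-tuples of functions as rows, so that $u^*y$ is the matrix with entries $\int_\To\overline{u_a}\,y_b$. If $u^0$ is an orthonormal basis of the eigenspace at $(V_0,k_0)$, then
\begin{equation}\label{frame}
u:=\Pi u^0\,(u^{0*}\Pi u^0)^{-1/2}
\end{equation}
is an orthonormal basis of the range of $\Pi$, analytic in $(V,k)$ with values in $H^2(\To)^m$. We call any such basis a \emph{frame} and put
\[
h:=u^*H(k)u,\qquad \psi:=e^{ikx}u,\qquad\text{so that}\quad H(k)u=uh,\quad H\psi=\psi h.
\]
If $\delta$ denotes the derivative with respect to $V$ in the direction $W$, then $u^*\delta u$ is anti-Hermitian and
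\begin{equation}\label{FH}
\delta h=u^*Wu+[h,u^*\delta u].
\end{equation}

At a symmetric point we take $e^{ik_0x}u^0$ real. Then
\begin{equation}\label{sym}
\psi(k_0-\kappa)=\overline{\psi(k_0+\kappa)},\qquad h(k_0-\kappa)=\overline{h(k_0+\kappa)},
\end{equation}
and at such points we only use frames with this property.

Fix $r\ge0$. The \emph{jet} of a point is the Taylor polynomial of $h(k_0+\kappa)$ of degree $r$. It belongs to the real vector space $J$ of all polynomials $Q(\kappa)$ of degree at most $r$ with Hermitian $m\times m$ coefficients. For a symmetric point we include in the definition of $J$ the condition $Q(-\kappa)=\overline{Q(\kappa)}$. A change of frame acts on $J$ by a \emph{gauge transformation} $Q\mapsto U^*QU$ modulo $O(|\kappa|^{r+1})$. Here $U(\kappa)$ is analytic and unitary, with $U(-\kappa)=\overline{U(\kappa)}$ at a symmetric point.

A \emph{configuration} is a list of $n$ pairwise inequivalent points. Its \emph{type} records the multiplicity of each point and whether it is symmetric. The jet of a configuration is an element of $\BJ:=J_1\times\dots\times J_n$, defined up to independent gauge transformations of the factors.

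\section{Description of the approach and proofs}\label{proofs}

We shall derive the main results from the following analogue of the multijet transversality theorem. It says that a condition on finitely many derivatives of the dispersion relation is at least as rare as a count of parameters predicts.

\begin{thm}\label{jets}
Fix $r$ and a type of configuration with $n'$ non-symmetric points. Let $S\subset\BJ$ be a gauge invariant semi-algebraic set of codimension at least $c$ in $\BJ$. Then the potentials which have a configuration of this type with jet in $S$ form a set of codimension at least $c-dn'$.
\end{thm}

\subsection{The main idea}\label{idea}

The Zariski closure of $S$ is invariant and has the same dimension as $S$. Removing singular loci repeatedly, we split it into finitely many invariant analytic submanifolds \cite[\S\S2.8, 3.3]{BCR}. So we may assume that $S$ is such a submanifold. By the Lindel\"of theorem it is also enough to work near one potential and one configuration. Choose frames $u_i(V,k)$ there and consider the analytic map
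\[
\Phi(V,\mathbf k):=\big(\text{the Taylor polynomial of }h_i(V,k_i+\kappa)\text{ of degree }r\big)_{i=1}^n\in\BJ.
\]
Here $\mathbf k\in\R^{dn'}$ lists the non-symmetric $k_i$, and the symmetric ones are kept fixed. The points of $\Phi^{-1}(S)$ at which $\Phi$ is transversal to $S$ form a set of codimension at least $c$. By Lemma \ref{codim}(a), it remains to prove that the other points form a set of infinite codimension.

At a non-transversal point, some $T=(T_i)\in\BJ^*\setminus\{0\}$ annihilates both the tangent space of $S$ and the range of $d\Phi$. We extend $T_i$ to a complex linear functional on all matrix functions $Q(\kappa)$, depending only on the Taylor polynomial of degree $r$. At a symmetric point the extension is fixed by the rule $T_i(Q^\flat)=T_i(Q)$, where $Q^\flat(\kappa):=Q(-\kappa)^t$. Since $T$ annihilates the tangent space of the gauge orbit,
\begin{equation}\label{N1}
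T_i([h_i,a])=0\quad\text{for all }i\text{ and all matrix polynomials }a(\kappa).
\end{equation}
Indeed, by linearity we may take $a$ anti-Hermitian and use the gauge transformations $e^{ta}$. At a symmetric point $h_i^\flat=h_i$, so $[h_i,a]^\flat=-[h_i,a^\flat]$. Hence we may first replace $a$ by $(a-a^\flat)/2$, and then $e^{ta}$ is admissible.

For a differential operator $L$ with smooth periodic coefficients put $L(k):=e^{-ikx}Le^{ikx}$ and
\begin{equation}\label{tau}
\tau(L):=\sum_iT_i\big((u_i^*L(k)u_i)|_{k=k_i+\kappa}\big).
\end{equation}
If $L$ has order at most one, this is an analytic function of $z=(V,\mathbf k,T)$. If $V$ is smooth, then $\tau(L)$ is defined for all $L$. By \eqref{FH} and \eqref{N1}, $T(\delta\Phi)=\tau(W)$. Thus
\begin{equation}\label{N2}
\tau(f)=0\quad\text{for all }f\in C^\infty(\To).
\end{equation}

Let $\CN$ be the set of all $z=(V,\mathbf k,T)$ with $T\neq0$ that satisfy the analytic equations \eqref{N1} and \eqref{N2}. By Lemma \ref{codim}(a),(b), Theorem \ref{jets} follows from the next statement.

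\begin{lem}\label{key}
The set $\CN$ contains no non-empty $c$-manifold, for any $c$.
\end{lem}

The idea is to differentiate \eqref{N2} along such a manifold in the direction of a harmonic of high frequency. The terms of the resulting expansion show that $\tau$ vanishes on differential operators of all orders, and this contradicts unique continuation.

Before we start, we symmetrise $\tau$ in the real case by replacing it with $L\mapsto\tau(L)+\tau(L^t)$, where $L^t$ is the formal transpose. This does not affect \eqref{N2}, and the new functional again has the form \eqref{tau}. Namely, by \eqref{sym} the symmetric terms are doubled, and each non-symmetric term acquires a companion at $-k_i$, with the frame $\overline{u_i(-k)}$ and the functional $Q\mapsto T_i(Q^\flat)$. From now on $i$ runs over this longer list, and
\begin{equation}\label{even}
\tau(L^t)=\tau(L)\quad\text{in the real case.}
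\end{equation}
The points of the configuration are inequivalent. So, if our neighbourhood is small, two different members of the list with the same quasimomentum modulo $\Gad$ correspond to disjoint spectral intervals. Hence, in both cases, the components $\psi_{i,a}(k_i;\cdot)$ of all the rows $\psi_i$ are linearly independent.

\subsection{The functional $\tau$ does not vanish locally}

In this subsection and the next, $V$ is smooth. Put
\[
K(x,y):=\sum_iT_i\Big(\big(\overline{\psi_{i,a}(k_i+\kappa;y)}\,\psi_{i,b}(k_i+\kappa;x)\big)_{a,b}\Big).
\]
Then $K(x+\gamma,y+\gamma)=K(x,y)$ for $\gamma\in\Gamma$, and
\begin{equation}\label{K}
\tau(L)=\int_\To(L_xK)(x,y)|_{y=x}\,dx.
\end{equation}

\begin{lem}\label{ucp}
Let $T\ne0$ and let $\Omega\subset\To$ be open and non-empty. Then $\tau(L)\ne0$ for some differential operator $L$ with coefficients in $C_0^\infty(\Omega)$.
\end{lem}

\begin{proof}
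We first show that the functions $\partial_k^\alpha\psi_{i,a}(k_i;\cdot)$, $|\alpha|\le r$, are linearly independent. For $\gamma\in\Gamma$ we have
\[
\partial_k^\alpha\psi_{i,a}(k_i;x+\gamma)=e^{ik_i\gamma}\big((i\gamma)^\alpha\psi_{i,a}(k_i;x)+\text{terms of lower degree in }\gamma\big).
\]
The functions $\gamma^\alpha e^{ik\gamma}$ on $\Gamma$, with $k$ distinct modulo $\Gad$, are linearly independent. So the terms with the largest $|\alpha|$ in a non-trivial linear relation would give a relation between the $\psi_{i,a}(k_i;\cdot)$, which is impossible. By the Leibniz rule, the coefficient of $\overline{\partial^\alpha_k\psi_{i,a}(y)}\,\partial^\beta_k\psi_{i,b}(x)$ in $K$ is $T_i(\kappa^{\alpha+\beta}I_{ab})/(\alpha!\beta!)$, where $I_{ab}$ is a matrix unit. Hence $K\not\equiv0$.

Let $\CF$ be the span of these functions. It is finite-dimensional, and it is invariant under $H$ because $H\psi_i=\psi_ih_i$. The elements of $\CF$ that vanish to infinite order at a given point also form an invariant subspace. If this subspace were non-zero, it would contain a non-zero solution of $Hf=Ef$ on $\R^d$. By Aronszajn's theorem \cite{Aro}, no such solution has a zero of infinite order. So the subspace is trivial.

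Suppose now that the lemma is false. By \eqref{K}, for $y\in\Omega$ the function $K(\cdot,y)\in\CF$ vanishes to infinite order at $y$, and so is zero. Then, for every $x$, the function $\overline{K(x,\cdot)}\in\CF$ vanishes on $\Omega$ and is zero as well. This contradicts $K\not\equiv0$.
\end{proof}

\subsection{Perturbation by a harmonic of high frequency}

Put $e_\theta(x):=e^{i\theta x}$. We solve the equation $[H,X]=-e_\theta$ asymptotically, as in the gauge transform method (see, e.g., \cite{So}). For $\theta\in\R^d\setminus\{0\}$ let
\[
\eta(x):=g(x)\theta,\qquad q(x):=\theta\cdot g(x)\theta,\qquad G:=\eta\cdot P+P\cdot\eta.
\]
Then $[H,e_\theta s]=e_\theta\big((q+G)s+[H,s]\big)$ for every differential operator $s$. Define $s_j=s_j(\theta)$ by
\begin{equation}\label{sj}
s_{-1}:=0,\qquad s_0:=-q^{-1},\qquad s_j:=-q^{-1}\big(Gs_{j-1}+[H,s_{j-2}]\big).
\end{equation}
By induction, $s_j$ is a differential operator of order $j$ with smooth periodic coefficients, and $s_j(t\theta)=t^{-2-j}s_j(\theta)$ for all real $t\neq0$. The commutator in \eqref{sj} has order at most $j-1$, so the principal symbol of $s_j$ is
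\begin{equation}\label{symbol}
-q^{-1}\big(-2\eta\cdot\xi/q\big)^j.
\end{equation}
The operator $X_\theta:=e_\theta(s_0+\dots+s_N)$ satisfies
\begin{equation}\label{X}
[H,X_\theta]=-e_\theta+e_\theta R_\theta,\qquad R_\theta:=Gs_N+[H,s_{N-1}+s_N].
\end{equation}
The coefficients of $R_\theta$ and all their derivatives are $O(|\theta|^{-N-1})$ as $|\theta|\to\infty$.

\begin{lem}\label{high}
Let $\CM$ be a $c$-manifold in the space of triples $(V,\mathbf k,T)$, and let $z\in\CM$ have smooth $V$.

\emph{(a)} Suppose that $\tau(f)=0$ on $\CM$ for all $f\in C^\infty(\To)$. Then at $z$, for all such $f$, all $j\ge0$ and all $\theta\in\R^d\setminus\{0\}$,
\begin{equation}\label{I}
\tau\big(fs_j+(-1)^js_j^*f\big)=0.
\end{equation}

\emph{(b)} Let $w$ be a smooth real periodic vector field. Suppose that $\tau(fw\cdot P)=0$ on $\CM$ for all $f\in C^\infty(\To)$. Then at $z$, for all $j\geq0$ and all $\theta\in\R^d\setminus\{0\}$,
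\begin{equation}\label{II}
\tau\big((w\cdot\theta)s_j+(w\cdot P)s_{j-1}+(-1)^{j-1}s_{j-1}^*(w\cdot P)\big)=0.
\end{equation}
\end{lem}

\begin{proof}
Put $L_0:=f$ in case (a) and $L_0:=w\cdot P$ in case (b). Fix $\theta_0\in\Gad\setminus\{0\}$ and a large integer $t$. Let $\theta$ and $\theta'$ run over the $c+1$ vectors $t\theta_0,2t\theta_0,\dots,(c+1)t\theta_0$. Denote by $\delta_\theta$ the derivative with respect to $V$ at $z$, extended by complex linearity, in the direction $e_\theta$. Put
\[
L:=e_{-\theta'}L_0,\qquad\beta(\theta,\theta'):=\delta_\theta\tau(L).
\]
Some non-trivial linear combination of the $c+1$ directions $(e_\theta,0,0)$ lies in the complexified tangent space of $\CM$. Since $\tau(L)=0$ on $\CM$, the matrix $\beta$ is singular.

Let us compute $\beta$ as $t\to\infty$. We consider one frame $u=u_i$, and all operators are taken in the fibre $k$. All the estimates below are in $L^2$ or in matrix norm, and they hold together with $r$ derivatives in $k$ at $k_i$. Differentiating $Hu=uh$, we find that $y:=(1-\Pi)\delta_\theta u$ satisfies
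\[
Hy-yh=-(1-\Pi)e_\theta u.
\]
On the other hand, $H(X_\theta u)-(X_\theta u)h=[H,X_\theta]u$. By \eqref{X}, the difference $y_1:=y-(1-\Pi)X_\theta u$ therefore satisfies
\[
(H+i\Pi)y_1-y_1h=-(1-\Pi)e_\theta R_\theta u=O(t^{-N-1});
\]
here we have also used $\Pi y_1=0$. The spectra of $H+i\Pi$ and $h$ are disjoint. So the map of $y_1$ on the left has a bounded inverse, which is analytic in $k$ and independent of $t$. Hence $y_1=O(t^{-N-1})$. Integration by parts gives $u^*X_\theta u=O(t^{-\infty})$. Therefore
\[
\delta_\theta u=X_\theta u+ua_\theta+O(t^{-N-1}),\qquad a_\theta:=u^*\delta_\theta u=O(1).
\]
We substitute this into $\delta_\theta(u^*Lu)=u^*L\,\delta_\theta u+(\delta_{-\theta}u)^*Lu$. Since $Lu$ and $L^*u$ are $O(t)$, and $u^*Lu=O(t^{-\infty})$, we obtain
\begin{equation}\label{beta}
\beta(\theta,\theta')=\tau\big(LX_\theta+X_{-\theta}^*L\big)+O(t^{-N}).
\end{equation}

The operator in \eqref{beta} is the product of $e_{\theta-\theta'}$ and an operator whose coefficients, with all their derivatives, are bounded in $t$. As $N$ is arbitrary, \eqref{K} shows that the off-diagonal entries of $\beta$ are $O(t^{-\infty})$. For $\theta'=\theta$ the operator equals
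\[
\sum_{j\le N}\big((e_{-\theta}L_0e_\theta)s_j+(-1)^js_j^*L_0\big),
\]
and $e_{-\theta}(w\cdot P)e_\theta=w\cdot P+w\cdot\theta$. Thus $\beta(\theta,\theta)$ has an asymptotic expansion in homogeneous functions of $\theta$. In case (a), the term of degree $-2-j$ is the left-hand side of \eqref{I}. In case (b), the term of degree $-1-j$ is the left-hand side of \eqref{II}.

Suppose that some term is non-zero at $\theta_0$, and let $-\nu$ be the degree of the first such term. Then $t^\nu\beta$ converges to an invertible diagonal matrix, although $\beta$ is singular. So all the terms vanish on $\Gad\setminus\{0\}$. By homogeneity and continuity they vanish for all $\theta\neq0$.
\end{proof}

\subsection{Proof of Lemma \ref{key}}

Suppose that $\CM\subset\CN$ is a non-empty $c$-manifold. By Lemma \ref{codim}(c) we can choose $z\in\CM$ with smooth $V$. By \eqref{N2}, the identities \eqref{I} hold at $z$. Put $\Omega:=\To$ in the real case and $\Omega:=\{B\ne0\}$ in the magnetic case. By Lemma \ref{ucp}, there is a least order $l$ of an operator with coefficients in $C_0^\infty(\Omega)$ that is not annihilated by $\tau$. By \eqref{K}, the $x$-derivatives of $K$ of order less than $l$ vanish on the diagonal over $\Omega$, while the homogeneous polynomial in $\zeta\in\R^d$
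\[
\omega(x,\zeta):=(-i\zeta\cdot\partial_x)^lK(x,y)|_{y=x}
\]
is non-zero for some $x\in\Omega$. On operators of order $l$ with coefficients in $C_0^\infty(\Omega)$, the value of $\tau$ depends only on the principal symbol. For $f\in C_0^\infty(\Omega)$, the symbols $f(\eta\cdot\xi)^l$ and $f(w\cdot\xi)(\eta\cdot\xi)^{l-1}$ give, respectively, the values
\begin{equation}\label{values}
\int f\,\omega(x,\eta)\,dx\qquad\text{and}\qquad\frac1l\int f\,(w\cdot\partial_\zeta\omega)(x,\eta)\,dx.
\end{equation}

\medskip
Case 1. The order $l$ is even. By \eqref{symbol}, the operator in \eqref{I} with $j=l$ has principal symbol $-2fq^{-1}(2\eta\cdot\xi/q)^l$. Since $f\in C_0^\infty(\Omega)$ is arbitrary, $\omega(x,g(x)\theta)=0$ for all $x\in\Omega$ and all $\theta$. This is a contradiction.

\medskip
Case 2. The order $l$ is odd and we are in the real case. If $L$ has order $l$ and coefficients in $C_0^\infty(\Omega)$, then $L+L^t$ has smaller order. By \eqref{even}, $2\tau(L)=\tau(L+L^t)=0$. This contradicts the choice of $l$.

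\medskip
Case 3. The order $l$ is odd and we are in the magnetic case. We first prove that for every smooth real periodic vector field $v$
\begin{equation}\label{current}
\tau(w\cdot P)=0\quad\text{on }\CM,\qquad\text{where }w:=gBv.
\end{equation}
By Lemma \ref{codim}(c) and continuity, it is enough to check this at the points of $\CM$ with smooth $V$.

Write $\nabla:=iP=\partial-iA$, so that $\nabla_j^*=-\nabla_j$ and $[\nabla_j,\nabla_k]=-iB_{jk}$. Let $\CR$ be the class of operators
\[
\nabla\cdot C\nabla+b\cdot\nabla+f,
\]
where the matrix $C$ is real and symmetric, the vector $b$ is real, and $f$ is any function, all smooth and periodic. This class is closed under taking adjoints and under multiplication by real functions. It contains the product of any two operators of the form $b\cdot\nabla+b_0$ with real $b$ and $b_0$. If an element of $\CR$ is formally self-adjoint, then $b=0$.

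Both $iG$ and $[H,s_0]$ are of the form $b\cdot\nabla+b_0$ with real $b$ and $b_0$. So $s_2\in\CR$ by \eqref{sj}. For real $f$ the operator $fs_2+s_2^*f\in\CR$ is formally self-adjoint. By \eqref{symbol} it therefore equals $\nabla\cdot C\nabla$ plus a function, with $C=8fq^{-3}\eta\eta^t$. We can choose $d(d+1)/2$ vectors $\theta$ so that the matrices $\eta\eta^t$ form a basis of the symmetric matrices at every $x$. Hence \eqref{I} with $j=2$, together with \eqref{N2}, shows that $\tau$ annihilates every formally self-adjoint element of $\CR$.

Now let $Y:=v\cdot\nabla+\frac12\operatorname{div}v$, so that $Y^*=-Y$. We have
\[
[\nabla_j,Y]=(\partial_jv)\cdot\nabla+\tfrac12\partial_j\operatorname{div}v-i(Bv)_j.
\]
Since $H=-\nabla\cdot g\nabla+V$, it follows that
\[
[H,Y]+(w\cdot P+P\cdot w)\in\CR.
\]
This operator is formally self-adjoint, so $\tau$ annihilates it. Also $\tau([H,Y])=0$, by \eqref{N1} and the identity $u_i^*[H,Y]u_i=[h_i,u_i^*Yu_i]$. As $P\cdot w-w\cdot P$ is a function, \eqref{current} follows.

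We return to the point $z$. Since $v$ in \eqref{current} may be multiplied by any function, Lemma \ref{high}(b) applies. Take $j=l$ and $w=fgBv_0$, with real $f\in C_0^\infty(\Omega)$ and a constant vector $v_0$. As $l$ is odd, the operator in \eqref{II} has principal symbol
\[
-2q^{-1}(2\eta\cdot\xi/q)^{l-1}\big(w\cdot\xi-(w\cdot\theta)(\eta\cdot\xi)/q\big).
\]
Fix $x\in\Omega$ and a non-zero vector $w$ in the range of $g(x)B(x)$, and put $\|\zeta\|^2:=\zeta\cdot g(x)^{-1}\zeta$. Since $f$ and $\theta$ are arbitrary, \eqref{values} gives, for all $\zeta\ne0$,
\[
w\cdot\partial_\zeta\omega=l\,\frac{w\cdot g^{-1}\zeta}{\|\zeta\|^2}\,\omega,\qquad\text{that is,}\qquad w\cdot\partial_\zeta\frac{\omega(x,\zeta)}{\|\zeta\|^l}=0.
\]
So, for $\zeta$ not parallel to $w$, the function $\omega/\|\zeta\|^l$ is constant on the line $\zeta+tw$. Its limits as $t\to\pm\infty$ are $\pm\omega(x,w)/\|w\|^l$, because $l$ is odd. The constant is therefore zero. As $d\ge2$, we conclude that $\omega(x,\cdot)=0$ for every $x\in\Omega$, a contradiction.

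\medskip
This proves Lemma \ref{key}, and with it Theorem \ref{jets}. \qed

\subsection{Crossings, critical points and edges}

It remains to count parameters. There are countably many types, so we may treat them one at a time. All the sets of jets below are defined by algebraic conditions with quantifiers, and so are semi-algebraic. They are gauge invariant, because the conditions do not depend on the frame.

\begin{proof}[Proof of Theorem \ref{main}]
We take $r=2$ and put $s:=m^2-1$. By Theorem \ref{jets}, it is enough to show that each forbidden set of jets has codimension greater than $dn'$.

(i) At a non-symmetric point, the requirement that $Q(0)$ be scalar amounts to $s$ conditions. This suffices if $s>d$. If $1\le s\le d$, the non-surjective linear maps $\R^d\to\R^s$ have codimension $d-s+1$, which gives $d+1$ in total. At a symmetric point $Q(0)$ is real, and the requirement that it be scalar has codimension $m(m+1)/2-1$. This is positive for $m\ge2$.

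(ii) Consider a transversal non-symmetric point, and fix the traceless part $Q^\circ$ of the jet. The point is critical exactly when the gradient of the scalar part equals $-\tr(\rho\,dQ^\circ(0))$ for some $\rho$ with $\tr\rho=1$. Such gradients form a subspace of codimension $d-s$, parametrised bijectively by $\rho$. So critical jets have codimension $s+(d-s)=d$. The equation $\det\rho=0$ is one more non-trivial condition. So is the degeneracy of the Hessian of $\lambda|_\Sigma$, since the quadratic terms of the scalar part are still free. At a simple symmetric point $Q$ is an even scalar polynomial. Such a point is always critical, and it is degenerate in codimension one.

(iii) By (i), we need only consider pairs of transversal points of which the symmetric ones are simple. Criticality of both points has codimension $dn'$, and the equality of their energies is one more condition.

Let $\CE$ be the union of the exceptional sets obtained so far, and let $V\notin\CE$. To prove finiteness, suppose that distinct critical points $(k_\nu,E_\nu)$ converge to a point $(k_0,E_0)$ with effective matrix $h$. The first derivatives of the effective matrix at $(k_\nu,E_\nu)$ are the compressions of $\partial_jh(k_\nu)$ to $\ker(h(k_\nu)-E_\nu)$. So there are Hermitian matrices $\rho_\nu$ of norm one, with ranges in these kernels, such that $\tr(\rho_\nu\partial_jh(k_\nu))=0$. Passing to a subsequence, we may assume that $\rho_\nu\to\rho$. Then $\rho$ satisfies \eqref{rho}, and so it is invertible by (ii). Hence for large $\nu$ the matrix $\rho_\nu$ is invertible, $h(k_\nu)=E_\nu I$, and $k_\nu$ is a critical point of $\lambda|_\Sigma$. But by (ii), $k_0$ is an isolated critical point of $\lambda|_\Sigma$. Thus critical points do not accumulate, and compactness completes the proof of (iii).

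(iv) If an edge $\mu$ is attained at $k_0$, then $h(k)-\mu I$ is semi-definite near $k_0$ and vanishes at $k_0$. Therefore
\begin{equation}\label{edge}
dh(k_0)=0.
\end{equation}
By (i) the point is simple, which gives A. By (ii) the Hessian is non-singular, and hence definite. By (iii) the point is unique up to equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{edges}(i)--(iii)]
By \eqref{edge}, at an edge $Q(0)$ is scalar and $dQ(0)=0$. At a non-symmetric point these conditions have codimension $d+(m^2-1)(d+1)$. At a symmetric point the linear coefficients of $Q$ are imaginary and antisymmetric, so the codimension is $m(m+1)/2-1+dm(m-1)/2$. If A fails, then $m\ge2$ at some point, and Theorem \ref{jets} gives (i).

For $n$ inequivalent points the same conditions have codimension at least $dn'$. The equality of the energies adds $n-1$ conditions, which gives (ii).

For (iii), by (i) and (ii) it remains to consider a simple point at which C fails. In the magnetic case it is non-symmetric. Take $r=3$. Since the point is an extremum, the cubic part of $Q$ vanishes on the kernel of the Hessian. If this kernel is a line, we have $d+2$ conditions. If it is larger, we have at least $d+3$. In both cases Theorem \ref{jets} gives codimension at least two.
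\end{proof}

\section{Counter-examples}\label{examples}

In this section we prove Theorem \ref{edges}(iv).

\subsection{A hypersurface of potentials with a degenerate edge}

We start from an edge of multiplicity two and split it. For the Hill operator with the potential $\Lambda\sin^2\pi x$, the length of the first band tends to $0$ and the length of the first gap tends to $\infty$ as $\Lambda\to\infty$ (see \cite{Si}). Choose two such potentials $a$ and $\tilde a$, with first bands of lengths $\ell$, $\tilde\ell$ and first gaps of lengths $\gamma$, $\tilde\gamma$, so that
\[
\gamma>\ell+1,\qquad(d-2)\tilde\ell<1,\qquad\tilde\gamma>\ell+\gamma.
\]
Put $V_0:=a(x_1)+a(x_2)+\sum_{j\ge3}\tilde a(x_j)$. By separation of variables, $-\Delta+V_0$ has a gap above its first band. With respect to the lattice $\Z^d$, the upper edge $\mu$ of this gap is attained exactly at $(\pi,0,0,\dots)$ and $(0,\pi,0,\dots)$. It is non-degenerate, because so are the edges of open gaps in dimension one \cite{ReSi}.

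With respect to $\Gamma=2\Z^d$, these two points merge into one symmetric double point at $k=0$. A frame there is given by
\[
\psi_1=\varphi_{\kappa_1}(x_1)\chi_{\kappa_2}(x_2)\Theta_\kappa,\qquad\psi_2=\chi_{\kappa_1}(x_1)\varphi_{\kappa_2}(x_2)\Theta_\kappa.
\]
Here $\chi_t$ is the Bloch solution for $a$ in the first band with quasimomentum $t$, and $\varphi_t$ is the one in the second band with quasimomentum $\pi+t$. The factor $\Theta_\kappa$ is the product of the first band solutions in the remaining variables. We normalise all of them so that \eqref{sym} holds and $\chi_0,\Theta_0>0$. Using this frame in place of $u^0$ in \eqref{frame}, we extend it to potentials $V$ near $V_0$. By \eqref{sym},
\[
h(V,\kappa)=h(V,0)+i(b\cdot\kappa)\begin{pmatrix}0&1\\-1&0\end{pmatrix}+Q(\kappa)+O(|\kappa|^3).
\]
Here $h(V,0)$ and $b=b(V)$ are real, and $Q$ is a real symmetric matrix of quadratic forms. At $V_0$ we have $h(V_0,0)=\mu I$ and $b=0$, and $Q$ is diagonal with positive definite entries. For $V$ near $V_0$, the upper edge of the gap is the minimum of the lower eigenvalue of $h(V,\kappa)$ over a fixed small ball.

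\begin{lem}\label{subm}
The map $V\mapsto(h^\circ(V,0),b_1(V))\in\R^3$ is a submersion at $V_0$.
\end{lem}

\begin{proof}
Since $h(V_0,\kappa)=\mu I+O(|\kappa|^2)$, the commutator in \eqref{FH} does not contribute. Write $\varphi=\varphi_0$, $\chi=\chi_0$, $\partial_t\varphi_t|_{t=0}=i\dot\varphi$ and $\partial_t\chi_t|_{t=0}=i\dot\chi$; these four functions are real. After division by $\Theta_0^2$, the claim is the linear independence of
\[
\varphi^2(x_1)\chi^2(x_2)-\chi^2(x_1)\varphi^2(x_2),\qquad(\varphi\chi)(x_1)\,(\varphi\chi)(x_2),\qquad(\varphi\dot\chi-\dot\varphi\chi)(x_1)\,(\varphi\chi)(x_2).
\]
The antiperiodic function $\varphi$ has a zero $x_0$. For $x_2=x_0$ only the first of the three functions survives, so it cannot occur in a linear relation. The function $\dot\varphi$ solves the same Hill equation as $\varphi$, because the Bloch function is stationary at $\pi$. It is not a multiple of $\varphi$, since $\dot\varphi(x+1)=-\dot\varphi(x)-\varphi(x)$. Hence $\dot\varphi(x_0)\ne0$. So for $x_1=x_0$ the third function survives, while the second does not.
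\end{proof}

Let $V$ be close to $V_0$, and suppose that $h(V,0)$ has eigenvalues $E$ and $E+\sigma$ with $\sigma>0$. Let $e$ be a real unit eigenvector for $E$, and define a positive definite matrix $M$ by $e\cdot Q(\kappa)e=\kappa\cdot M\kappa$. The determinant of $h(V,\kappa)-E$ is even in $\kappa$, and
\[
\det(h(V,\kappa)-E)=\big[\sigma\,\kappa\cdot M\kappa-(b\cdot\kappa)^2\big]+\det Q(\kappa)+O\big((\sigma+|b|)|\kappa|^4+|\kappa|^6\big).
\]
Moreover, $\det Q(\kappa)\ge c|\kappa|^4$ with $c>0$ independent of $V$, and the trace of $h(V,\kappa)-E$ is positive. Suppose that
\[
F(V):=\sigma-b\cdot M^{-1}b=0.
\]
Then the quadratic form in square brackets is non-negative and degenerate. So $h(V,\kappa)>E$ for $\kappa\ne0$ in a fixed small ball, and $E$ is the upper edge of the gap. It is attained only at $k=0$, where it is a simple eigenvalue. The quadratic part of the Bloch function at $k=0$ is the form in square brackets divided by $\sigma$. Thus C fails.

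The function $F$ is analytic where $\sigma>0$, and it remains to find a regular zero of $F$. By Lemma \ref{subm} there is an analytic family $V(s,t)$ with $V(0,0)=V_0$, $h^\circ(V,0)=\diag(-s,s)$ and $b_1=t$. For $s>0$ we have $\sigma=2s$ and $e=(1,0)^t$. So on this family $F=2s-b\cdot M^{-1}b$ extends analytically to a neighbourhood of $(0,0)$, and $b=O(|s|+|t|)$. By the implicit function theorem, $F$ vanishes on a curve $s=s(t)$ along which $\partial_sF\ne0$. For small $t\neq0$ we have $s(t)>0$, because $b\ne0$. Near the corresponding potential, $\{F=0\}$ is the required hypersurface. By Lemma \ref{codim}(c), it contains smooth potentials.

\subsection{An edge attained on a circle}

Let $d\ge3$, $\Gamma=(2\pi\Z)^d$, $g=I$, $V=0$ and
\[
A=(\cos x_3,\sin x_3,0,\dots,0).
\]
Apply the Fourier transform in all variables except $x_3$, and write the dual variables as $(\xi_1,\xi_2)=\varrho(\cos\phi,\sin\phi)$ and $\xi'=(\xi_4,\dots,\xi_d)$. Then $H$ becomes the family of Mathieu operators
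\[
-\partial_3^2+1+\varrho^2-2\varrho\cos(x_3-\phi)+|\xi'|^2.
\]
For $\xi'=0$, the bottom $E(\varrho)$ of the spectrum of this operator is its lowest periodic eigenvalue, and it does not depend on $\phi$. Clearly $E(\varrho)\ge(\varrho-1)^2$. Second order perturbation theory gives $E(\varrho)=1-\varrho^2+O(\varrho^3)$ as $\varrho\to0$. Hence $E$ attains its minimum at some $\varrho_0>0$. The bottom of $\sigma(H)$ is therefore attained at every point of the circle
\[
k=(\varrho_0\cos\phi,\varrho_0\sin\phi,0,\dots,0).
\]
Thus B fails, and the proof of Theorem \ref{edges} is complete. In particular, the finiteness theorem of \cite{FiKa} does not extend to magnetic operators in dimension three or higher.

\end{document}
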